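\documentclass[11pt, reqno]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,linktocpage]{hyperref}
\parskip\smallskipamount

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title[Howard's Policy Iteration on Deterministic MDPs with Random Rewards]{A Superpolynomial Lower Bound for Howard's Policy Iteration on Deterministic MDPs with Random Rewards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Howard's Policy Iteration (PI) was recently shown to need exponentially many iterations on Deterministic Markov Decision Problems (DMDPs) with finely tuned rewards. We show that it can be slow without any tuning of the rewards. We construct digraphs of size $n$ on which, with independent uniform rewards and the usual myopic initial policy, Howard's PI takes $2^{n^{\Omega(1)}}$ iterations with high probability. The same holds for Gaussian rewards, so the smoothed complexity of the algorithm on DMDPs is superpolynomial at every noise level. The result covers the mean-payoff criterion and discount factors close to $1$. We also prove that predicting the output of Howard's PI on DMDPs is PSPACE-complete, and that it takes fewer than $n2^n$ iterations on every $n$-state discounted DMDP, whatever the number of actions. The lower bounds rest on a way of making the algorithm execute programs.
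\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:introduction}

A Markov Decision Problem (MDP) (Puterman~\cite{Puterman}) models an agent that moves between \emph{states} by choosing \emph{actions}, and collects a reward for each move. In a Deterministic MDP (DMDP), the state and the action determine the next state. A DMDP is therefore a directed multigraph with a reward on each edge, and a \emph{policy} picks one outgoing edge at each vertex. The aim is to find a policy that maximises either the discounted sum of the rewards or their long-run mean. The second criterion contains the minimum mean cycle problem.

Policy Iteration (PI) solves MDPs by evaluating a policy, switching some states to better actions, and repeating. Its original form, Howard's PI~\cite{Howard}, switches every state to its best action. This algorithm is among the fastest in experiments on cycle means (Dasdan~\cite{Dasdan}), yet its complexity on DMDPs was unknown for decades. Goenka \emph{et al.}~\cite{Goenka} proved exponential upper bounds. Zhong and Ye~\cite{ZhongYe} have now proved an exponential lower bound, using rewards that satisfy exact cancellations.

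This leaves the good behaviour of the algorithm unexplained. The Simplex method was in the same position until Spielman and Teng~\cite{SpielmanTeng} showed that a little random noise makes one of its variants polynomial. There are good reasons to expect the same of Howard's PI on DMDPs. Noise destroys exact cancellations. Under the mean-payoff criterion, the algorithm is polynomial when the rewards are integers of logarithmic bit length~\cite{ZhongYe}. Moreover, a form of PI that raises the discount factor gradually does run in smoothed polynomial time on every graph (Loff and Skomra~\cite{LoffSkomra24, LoffSkomra26}). In this article we show that the expectation is false, even when the rewards consist of nothing but noise.

\subsection{Results.}
Our main result is Theorem~\ref{thm:main}. For every large $n$, we give a multigraph with at most $n$ edges such that, when the rewards are independent and uniform on $[0,1]$, Howard's PI takes at least
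\begin{equation}
\label{eqn:lb}
2^{n^{\beta}}
\end{equation}
iterations with probability tending to $1$. Here $\beta>0$ is an absolute constant. The initial policy is the customary one, which maximises the immediate reward, so only the graph is chosen adversarially. The bound holds under the mean-payoff criterion and for all discount factors sufficiently close to $1$. The uniform distribution may be replaced by any distribution with a bounded density and a finite third moment. In particular, no amount of Gaussian noise makes Howard's PI polynomial on DMDPs.

Earlier exponential lower bounds for PI build a binary counter into the rewards, which we are not free to do. Instead we show that Howard's PI can run a \emph{program} (Theorem~\ref{thm:sim}). The program may compare the rewards of certain paths, and it keeps running as long as it regularly supplies a cycle that is better than the previous one. We then write a program that searches the random rewards for pairs of paths of nearly equal reward, and uses these pairs to improve the cycle by very small amounts. Smaller improvements leave more time for searching, and a longer search finds closer pairs. The $i$-th improvement has size $O(1/i)$ until an exponentially small floor is reached, so exponentially many improvements fit into a bounded range.

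We obtain two further results for arbitrary rewards. First, it is PSPACE-complete to decide whether the policy that Howard's PI returns on a DMDP uses a given action (Theorem~\ref{thm:pspace}). Second, on every discounted DMDP with $n$ states, Howard's PI takes fewer than
\begin{equation}
\label{eqn:ub}
n\,2^{n}
\end{equation}
iterations (Theorem~\ref{thm:upper}). With $k\ge3$ actions per state, the bound of Goenka \emph{et al.}~\cite{Goenka} is $\poly(n,k)\cdot(k+1)!^{n/(k+1)}$. Its base exceeds $2.2$ and grows like $k/e$. Together with the lower bound of Zhong and Ye, \eqref{eqn:ub} shows that the worst case is $2^{\Theta(n)}$ uniformly in $k\ge2$.

Section~\ref{sec:background} contains definitions and related work. Section~\ref{sec:programs} proves the simulation theorem. Section~\ref{sec:random} proves \eqref{eqn:lb}, using from Section~\ref{sec:programs} only the definitions and the statement of Theorem~\ref{thm:sim}. Section~\ref{sec:arbitrary} treats arbitrary rewards.

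\section{Policy iteration}
\label{sec:background}

We define the algorithm under both criteria, relate the two versions, and then review earlier work.

\subsection{Deterministic Markov Decision Problems.}

\begin{definition}
A DMDP is a finite directed multigraph in which every vertex has an outgoing edge, together with a reward $R(e)\in\mathbb{R}$ for each edge $e$. Vertices are called \emph{states}, and edges are also called \emph{actions}. A \emph{policy} $\pi$ chooses one outgoing edge at each state. It is \emph{myopic} if it chooses an edge of largest reward at each state.
\end{definition}

The number of actions may vary from state to state. For a path or cycle $P$, we write $R(P)$ for its total reward. The \emph{mean} of a cycle is its reward divided by its length.

\begin{definition}
Let $e_0,e_1,\dots$ be the edges traversed by following $\pi$ from $s$. For a discount factor $\gamma\in[0,1)$, the \emph{value} of $s$ is $V^\pi(s)=\sum_{t\ge0}\gamma^tR(e_t)$. We write $\lambda^\pi(s)$ for the mean of the cycle that is eventually reached. The \emph{bias} $h^\pi$ is the function that sums to zero over each cycle of $\pi$ and satisfies
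\begin{equation}
\label{eqn:bias}
h^\pi(s)=R(e)-\lambda^\pi(s)+h^\pi(s')\qquad\text{for each edge $e=(s,s')$ of $\pi$.}
\end{equation}
\end{definition}

\subsection{Howard's switching rule.}

\begin{definition}
Under a policy $\pi$, the \emph{discounted score} of an edge $e=(s,s')$ is $R(e)+\gamma V^\pi(s')$. Its \emph{mean-payoff score} is the pair $(\lambda^\pi(s'),\,R(e)+h^\pi(s'))$, where pairs are ordered lexicographically. Under either criterion, an iteration of \emph{Howard's PI} gives every state an outgoing edge of maximum score, retaining the current edge if it is one. The algorithm stops when no state changes.
\end{definition}

Both versions terminate at an optimal policy (Puterman~\cite{Puterman}, Hansen and Zwick~\cite{HansenZwick}). We call $\pi_0,\pi_1,\dots$ a \emph{greedy sequence} if, at every state, $\pi_{t+1}$ uses an edge of maximum mean-payoff score under $\pi_t$. Here ties may be broken in any way. We regard a finite run as an infinite sequence by repeating its last policy.

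\begin{lemma}
\label{lem:monotone}
In a greedy sequence, the smallest mean of a cycle of $\pi_t$ is nondecreasing in $t$.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda^{\pi_t}$ and $h=h^{\pi_t}$, and let $C$ be a cycle of $\pi_{t+1}$. Each edge $e=(s,s')$ of $C$ has $\lambda(s')\ge\lambda(s)$, so $\lambda$ is constant on $C$. Hence $R(e)+h(s')\ge h(s)+\lambda(s)$. Summing over $C$ shows that its mean is at least $\lambda(s)$.
\end{proof}

\begin{lemma}
\label{lem:discount}
Consider a DMDP with at most $n$ states and $|R(e)|\le\rho$ for all $e$, and let $0<\Delta\le\rho$. Suppose that under every policy, any two unequal mean-payoff scores at the same state differ by at least $\Delta$ in the first coordinate in which they differ. If $1-\gamma\le\Delta/(40n^2\rho)$, then of two edges at a state, one with strictly larger mean-payoff score has strictly larger discounted score. In particular, every discounted run of Howard's PI is a greedy sequence.
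\end{lemma}
\begin{proof}
Fix a policy, and let $s_0,s_1,\dots$ be a trajectory under it. By \eqref{eqn:bias}, we have $|h|\le2n\rho$ and
\[
V(s_0)=\frac{\lambda(s_0)}{1-\gamma}+h(s_0)-(1-\gamma)\sum_{t\ge0}\gamma^th(s_{t+1}).
\]
As $h$ sums to zero over each cycle, the partial sums of $h(s_1),h(s_2),\dots$ are at most $2n^2\rho$ in absolute value. By Abel summation, so is the last series. Thus the discounted score of $e=(s,s')$ is within $4n^2\rho(1-\gamma)\le\Delta/10$ of
\[
\frac{\gamma\lambda(s')}{1-\gamma}+\big(R(e)+h(s')\big).
\]
If two scores differ in the first coordinate, then the first terms differ by at least $20n^2\rho$ and the second terms by at most $6n\rho$. If they differ only in the second coordinate, then the first terms agree and the second terms differ by at least $\Delta$. In both cases the order is preserved.
\end{proof}

\subsection{Known results on complexity.}
Howard's PI takes a number of iterations polynomial in the size of the MDP and in $1/(1-\gamma)$ (Ye~\cite{Ye}, Hansen \emph{et al.}~\cite{HMZ}). Superpolynomial lower bounds therefore require $\gamma$ to be very close to $1$. For stochastic MDPs, exponential lower bounds are due to Fearnley~\cite{Fearnley} and Hollanders \emph{et al.}~\cite{Hollanders}, following work of Friedmann~\cite{Friedmann} on games. Christ and Yannakakis~\cite{ChristYannakakis} prove a superpolynomial smoothed lower bound. Their instances use stochastic transitions and carefully chosen parameters, which are perturbed by an inverse-polynomial amount.

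On DMDPs, the max-gain Simplex rule is strongly polynomial (Post and Ye~\cite{PostYe}). For Howard's PI, the best lower bound was quadratic (Hansen and Zwick~\cite{HansenZwick}) until Zhong and Ye~\cite{ZhongYe} obtained $2^{\Omega(n)}$ under both criteria. They need only two actions per state in the discounted case. The upper bounds of Goenka \emph{et al.}~\cite{Goenka} come from counting cycles in digraphs, and give $\poly(n)\cdot((1+\sqrt5)/2)^n$ for two actions. Loff and Skomra~\cite{LoffSkomra24, LoffSkomra26} and Asadi \emph{et al.}~\cite{Asadi} give algorithms with smoothed polynomial complexity for deterministic games, and hence for DMDPs. These algorithms differ from Howard's. We know of no earlier superpolynomial lower bound for Howard's PI on DMDPs with perturbed rewards.

Adler \emph{et al.}~\cite{Adler} exhibit a pivoting rule whose path is PSPACE-complete to predict. Fearnley and Savani prove PSPACE-completeness for Dantzig's rule on stochastic MDPs~\cite{FS15} and for all-switches strategy improvement on two-player games~\cite{FS18}. Theorem~\ref{thm:pspace} needs neither chance nor an opponent.

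\section{Running programs in digraphs}
\label{sec:programs}

In this section we show that a greedy sequence can execute a program. The construction borrows three ideas. Two disjoint cycles that overtake each other, with improvements hidden behind long detours, are used by Zhong and Ye~\cite{ZhongYe}. Chains that release one improvement per iteration go back to the deceleration lanes of Friedmann~\cite{Friedmann} and Fearnley~\cite{Fearnley}. Fearnley and Savani~\cite{FS15,FS18} evaluate clocked circuits in two copies that feed each other. What we need in addition is that the logic works in a DMDP, tolerates noise on every edge, and can test that noise exactly without closing a cycle.

\subsection{Definitions.}

\begin{definition}
Fix integers $m\ge1$ and $f,\ell\ge2$. A \emph{lane} from a state $u$ to a state $v$ has \emph{junctions} $j_0,\dots,j_m$, edges $(u,j_0)$ and $(j_m,v)$, and $m$ \emph{fans}. The $i$-th fan consists of $f$ internally disjoint paths from $j_{i-1}$ to $j_i$, called \emph{branches}. Each branch has $\ell$ interior states, numbered $1,\dots,\ell$ in order. A \emph{route} is a path from $u$ to $v$ through the lane, and is named by its $m$ choices of branch.

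A \emph{ring} has three states $u_0,u_1,g$ and, for each \emph{direction} $d\in\{0,1\}$, an edge $(u_d,g)$ and two lanes $Y_d,Z_d$ from $u_d$ to $u_{1-d}$. The four lanes are internally disjoint. We call $u_0$ the \emph{root}.
\end{definition}

All routes have the same length $\Lambda$, and every cycle of a ring consists of two routes. A \emph{$Y$-cycle} is a route of $Y_0$ followed by a route of $Y_1$. Given rewards on a ring, put
\[
\kappa_d=R(u_{1-d},g)-R(u_d,g),\qquad\text{so that }\kappa_0+\kappa_1=0.
\]

\begin{definition}
A \emph{program} describes a \emph{round} of computation. A round takes place on a ring with rewards, at a \emph{height} $w\in\mathbb{R}$, and starts from a \emph{memory} $x$, which is a bit string of fixed length. It asks a sequence of queries of two kinds.
\begin{itemize}
\item A \emph{comparison} names routes $y$ of $Y_d$ and $z$ of $Z_d$, and asks whether $R(y)>R(z)$.
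\item A \emph{height query} names a route $y$ of $Y_d$, and asks whether $R(y)+\kappa_d>w$.
\end{itemize}
The round then outputs a $Y$-cycle and a new memory. The number, kinds and directions of the queries are fixed. The routes in each query, and the output, are computed by Boolean circuits from $x$ and the earlier answers. The \emph{size} of the program is the length of this description.
\end{definition}

A program sees the rewards and the height only through its queries, and it does not depend on $\ell$. We execute it on two rings, numbered $0$ and $1$. The \emph{initial data} are a memory $x_0$ and $Y$-cycles $C_{-1}$ of ring $1$ and $C_0$ of ring $0$. Round $i\ge1$ takes place on ring $i\bmod2$, with memory $x_{i-1}$ and height $R(C_{i-1})/2$. It outputs $C_i$ and $x_i$. The round \emph{succeeds} if $R(C_i)>R(C_{i-1})$ and none of its queries compares equal numbers.

\begin{theorem}
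\label{thm:sim}
Given $m$, $f$, a program and initial data, one can construct an integer $T$, a multigraph on $n$ states containing two rings, integer \emph{costs} $c(e)\ge0$, and a policy $\pi_0$ with the following properties.
\begin{enumerate}[(1)]
\item The construction time, the costs and $T$ are polynomial in $m$, $f$ and the size of the program.
\item The cycles of cost zero are exactly the cycles of the two rings.
\item Let $R(e)=-c(e)+\xi(e)$, where $|\xi(e)|\le1/(8n)$ for every edge. Suppose that $R(C_{-1})<R(C_0)$ and that rounds $1,\dots,N$ succeed. Then in every greedy sequence starting at $\pi_0$, the cycles of $\pi_{iT}$ are $C_{i-1}$ and $C_i$, for $0\le i\le N$.
\end{enumerate}
\end{theorem}

The next lemma lets us ignore $\xi$ in almost every decision. Suppose that a policy contains a cycle $C$ of cost zero. Let $D(s)$ be the total cost of the policy's path from $s$ to $C$, with $D(s)=\infty$ if $s$ does not reach $C$. The \emph{price} of an edge $e=(s,s')$ is $c(e)+D(s')$.

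\begin{lemma}
\label{lem:price}
In an $n$-state DMDP, let $R=-c+\xi$ with integer costs $c\ge0$ and $|\xi|\le1/(8n)$.
\begin{enumerate}[(1)]
\item If all cycles of $\pi_0$ have cost zero, then so do all cycles in a greedy sequence starting at $\pi_0$.
\item Suppose that $C$ has cost zero and is the unique cycle of largest mean in a policy. At a state with an edge of finite price, every edge of maximum mean-payoff score has minimum price.
\end{enumerate}
\end{lemma}
\begin{proof}
A cycle of cost zero has mean at least $-1/(8n)$, and any other cycle has mean at most $-7/(8n)$. So (1) follows from Lemma~\ref{lem:monotone}. For (2), the first coordinate of the score is largest exactly for the edges of finite price. Fix a state $r$ on $C$. The mean of $C$ is at most $1/(8n)$ in absolute value. By \eqref{eqn:bias}, for each such edge $e=(s,s')$, the number $h(r)-R(e)-h(s')$ is within $(2n+1)/(8n)<1/2$ of its price, and prices are integers.
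\end{proof}

\subsection{Construction.}
The graph has two identical \emph{halves}, each containing one ring. A round takes $T$ iterations, where $T$ is determined by the wiring below. Put $\ell=T+3$, let $\Phi$ be the number of states in a ring, and set
\[
L=2\Phi,\qquad U=4L,\qquad H=TL+3U,\qquad a_t=3H-tL\quad(0\le t\le T).
\]
We shall use the relations $\ell<\Phi$, $\;a_T>2H$ and $a_T+H=a_0+3U$. Informally, $a_t$ is the best price on offer at time $t$ of a round, and a gate signals the bit $1$ by attaining this price on time.

We describe one half. Write $r$ for the root of its ring and $q_0$ for the root of the \emph{other} ring. The edges of the ring have cost $0$.

\noindent\textbf{Clock.} There are states $q_1,\dots,q_T$. State $q_i$ has an edge of cost $0$ to $q_{i-1}$, an edge of cost $2H-i$ to $q_0$, and an edge of cost $2H$ to $r$.

\noindent\textbf{Gates.} A \emph{gate} is a state with a \emph{layer} $t\in\{2,\dots,T-1\}$, an integer \emph{threshold} $\theta\in[a_{t-1},a_0+2]$, and a set of \emph{inputs}. The inputs are gates, relays or ring states of the same half. The gate has an edge of cost $2U$ to each input, and an edge of cost $0$ to a private state, its \emph{timer}. The timer has an edge of cost $\theta+2U$ to $q_{t-2}$ and an edge of cost $a_t$ to $q_{t-1}$. The gate \emph{fires} if it uses the edge to its timer at time $t$ of the round.

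\noindent\textbf{Outputs.} For each memory bit there is an \emph{output state}, with an edge of cost $0$ to $r$ and an edge of cost $1$ to a gate of layer $T-1$.

\noindent\textbf{Relays.} A \emph{relay} of layer $t\ge3$ is a state with an edge of cost $1$ to a gate of layer $t-1$ and an edge of cost $a_{t-1}+3$ to $q_{t-1}$. For each memory bit there is also a relay of layer $1$. It has an edge of cost $a_0+1$ to the corresponding output state of the other half, and an edge of cost $a_0+3$ to $q_0$.

\noindent\textbf{Slots.} Each query is assigned a time, its \emph{slot}, and there is a \emph{final slot} at time $T-3$. The slots occur in order, are at least $3$, and are at least $4$ apart. Each slot has a \emph{sink}. This is $u_{1-d}$ for a comparison in direction $d$, it is $g$ for a height query, and it is $r$ for the final slot.

For each slot, fix a bijection $\varphi$ from the ring states to $\{0,\dots,\Phi-1\}$ that vanishes at the sink. For a query in direction $d$, we require $\varphi$ to decrease along all edges of $Y_d$ and $Z_d$. For the final slot, we require it to decrease along all edges of $Y_0$ and $Y_1$ except the one leaving $r$. Slot $t$ contributes the following edges.
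\begin{itemize}
\item Each ring state $s$ has an edge of cost $\varphi(s)$ to a private gate of layer $t$, its \emph{selector}.
\item Each ring state has a \emph{default edge} of cost $a_t+\Phi$ to $q_t$.
\item For a query in direction $d$, the first junction of $Y_d$ has an edge of cost $a_{t+2}$ to $q_{t+2}$.
\item For the final slot, $r$ has an edge of cost $a_{t+1}$ to $q_{t+1}$.
\end{itemize}

\noindent\textbf{Resting and parking.} A time $\tau\in\{0,\dots,T-1\}$ is a \emph{rest time} unless it equals $t$, $t+1$ or $t+2$ for a slot $t$. For each rest time $\tau$, each ring state has a \emph{rest edge} of cost $a_\tau$ to $q_\tau$. In addition, state number $p$ of each branch has a \emph{parking edge} of cost $\Phi+p$ to $r$.

\noindent\textbf{Wiring.} The analysis will establish three facts.
\begin{enumerate}[(W1)]
\item A gate of layer $t$ and threshold $a_{t-1}+1$, whose inputs are gates of layer $t-1$, fires if and only if none of its inputs fires.
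\item A gate of layer $t+1$ and threshold $a_{t-1}+2$, whose only input is a relay of layer $t$, fires if and only if the relay's gate does not fire. For $t=1$, it fires if and only if the memory bit is $0$.
\item If slot $t$ holds a query in direction $d$, then a gate of layer $t+4$ and threshold $a_{t+1}$, whose only input is $u_d$, fires if and only if the answer is no.
\end{enumerate}
Thus we have NOR gates, and we can negate a bit in either one layer or two. So a bit held in layer $t$, and its negation, can both be reproduced in every layer from $t+2$ on. We can therefore lay out the circuits of the program in layers, with the slots far enough apart, so that two conditions hold. First, the gate of each output state fires exactly when the new memory bit is $0$. Second, the selectors that fire in a slot are exactly those of the following \emph{selected} states:
\begin{itemize}
\item for a comparison, the states of $y$ and $z$ other than $u_d$;
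\item for a height query, $g$ and the states of $y$ other than $u_d$;
\item for the final slot, the states of the output cycle.
\end{itemize}
All interior states of a branch are selected together. Hence the number of layers does not depend on $\ell$, and we can fix a polynomial $T$ before setting $\ell=T+3$. This gives part (1) of Theorem~\ref{thm:sim}.

Edges out of timers and relays have positive cost. So do edges from gates to inputs, edges into output states, and edges that enter a clock from outside. A cycle of cost zero therefore contains only ring states. Parking edges and edges between the two rings also have positive cost, which gives part (2).

\subsection{Analysis of a round.}
Given a $Y$-cycle $C$, call the half containing it \emph{idle} and the other half \emph{working}.

\begin{definition}
A policy is \emph{ready} with cycle $C$ and memory $x$ if the following hold.
\begin{enumerate}[(R1)]
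\item Its cycles are $C$ and one cycle of the working ring, and the latter has smaller mean.
\item In each branch of the idle ring that is not on $C$, states $1,\dots,T+1$ use their parking edges.
\item Each idle output state points to the idle root if its bit of $x$ is $1$, and otherwise leads to the cycle in the working ring.
\item No clock state or ring state of the working half points to the idle root.
\end{enumerate}
\end{definition}

Let $\pi_0$ follow $C_{-1}$ and $C_0$, park all other branch states, and send the remaining ring states of each half to its $q_1$. Let it send all clock states to the root of ring $1$, gates to their timers, and timers and relays of layer $t$ to $q_{t-1}$. Each output state goes to its root if its bit of $x_0$ is $1$, and to its gate otherwise. When $R(C_{-1})<R(C_0)$, this policy is ready with $C_0$ and $x_0$. Part (3) of Theorem~\ref{thm:sim} now follows by repeated use of the next lemma.

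\begin{lemma}
\label{lem:round}
Let $R=-c+\xi$ with $|\xi|\le1/(8n)$. Let $\pi_0,\pi_1,\dots$ be any greedy sequence whose first policy is ready with $C$ and $x$. Suppose that the round on the working ring with memory $x$ and height $R(C)/2$ succeeds, with output $C'$ and $x'$. Then $\pi_T$ is ready with $C'$ and $x'$.
\end{lemma}

\begin{proof}
For $\tau<T$, let $D_\tau$ denote cost to $C$ under $\pi_\tau$, and define prices at time $\tau$ accordingly. We shall see that $C$ persists, and that the policy has no cycle in the working ring at times $1,\dots,T-1$. By Lemma~\ref{lem:price}, $C$ is then the unique best cycle at each time $\tau<T$. So at time $\tau+1$ each state uses an edge whose price was minimum at time $\tau$, provided this minimum is finite. Every assertion below about $\pi_\tau$ applies this rule only at earlier times, so the steps form a single induction on time.

\noindent\textit{Step 1: the idle ring.} Every edge leaving the idle ring has price at least $U$. Indeed, it either costs at least $a_T$ or enters a gate, and every path from a gate to $C$ uses an edge to an input or an edge out of a timer.

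We claim that at time $\tau\le T$ the policy contains $C$, and that states $1,\dots,T+1-\tau$ of each unused idle branch are parked. This holds at time $0$. Suppose it holds at time $\tau<T$. A branch state numbered $p\le T-\tau$ sees price $\Phi+p<U$ on its parking edge and price $\Phi+p+1$ on its ring edge, so it stays parked. A state of $C$ sees price $0$ on its current edge. Its other ring edges lead to $g$, to a parked state, or to the first junction of a $Z$-lane, all of whose ring successors are parked. So all its other edges have positive price, and $C$ persists.

In Steps 2--6, the names of states refer to the working half.

\noindent\textit{Step 2: the clock and the timers.} By (R1) and (R4), $D_0(q_i)=\infty$ for $i\ge1$. Comparing the three edges at $q_i$ shows inductively that at time $\tau\ge1$ the states $q_1,\dots,q_\tau$ use their edges of cost $0$, while each later $q_i$ uses its edge of cost $2H-i$. Thus $D_\tau(q_i)=0$ for $i\le\tau$, and $D_\tau(q_i)\ge H$ for $i>\tau$.

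Call the working half without its clock the \emph{body}. An edge from the body to $q_i$ is \emph{premature} at times $\tau<i$. Its price is then at least $a_T+H=a_0+3U$.

Let $v$ be the timer of a gate of layer $t$ and threshold $\theta$. Before time $t-2$, both its edges are premature. At time $t-2$, one is premature and the other has price $\theta+2U<a_0+3U$. From time $t-1$ on, its cheaper edge has price $a_t$. Since $\theta+2U\ge a_{t-2}+U$, we obtain
\begin{equation}
\label{eqn:timer}
D_\tau(v)\ge a_\tau+U\quad(\tau<t),\qquad D_{t-1}(v)=\theta+2U,\qquad D_\tau(v)=a_t\quad(\tau\ge t).
\end{equation}
A path can leave the body only from a timer, by an edge of cost at least $a_i$ to some $q_i$, or by an edge of cost $a_0+1$ from a relay of layer $1$. Hence
\begin{equation}
\label{eqn:floor}
D_\tau(s)\ge a_\tau\qquad\text{for every body state }s.
\end{equation}

\noindent\textit{Step 3: gates and relays.} Let $s$ be a gate of layer $t$ and threshold $\theta$. By \eqref{eqn:timer}, it fires if all its inputs have $D_{t-1}>\theta$, and does not fire if some input has $D_{t-1}<\theta$. By \eqref{eqn:floor}, its edges to inputs have price at least $a_\tau+2U$ at time $\tau$. Therefore:
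\begin{itemize}
\item $D_\tau(s)\ge a_\tau+U$ for $\tau<t$;
\item $D_t(s)=a_t$ if $s$ fires, and $D_t(s)\ge a_t+U$ otherwise;
\item $D_\tau(s)\ge\min\{a_t,a_\tau+U\}$ for $\tau>t$;
\item at those of the times $t+1,t+2,t+3$ that lie in the round, $s$ points to its timer, and so has cost $a_t$ to $C$.
\end{itemize}
The second item gives (W1).

A relay of layer $t\ge3$ points to its gate at time $t$ exactly when that gate fired. It then has $D_t=a_{t-1}+1$, and otherwise has $D_t=a_{t-1}+3$. By (R3), an idle output state has $D_0=0$ if its bit is $1$ and $D_0=\infty$ otherwise. In both cases it has $D_1=0$. So a relay of layer $1$ has $D_1=a_0+1$ if its bit is $1$, and $D_1=a_0+3$ otherwise. This gives (W2).

\noindent\textit{Step 4: rest times.} Let $\tau$ be a rest time. No ring state points to $q_\tau$ at time $\tau$. For $\tau=0$ this is (R4). For $\tau>0$ that edge was premature at time $\tau-1$, and hence dearer than the rest edge to $q_0$. No selector has layer $\tau$. By Steps 2 and 3, every edge leaving the ring, except the rest edges to $q_\tau$, therefore has price greater than $a_\tau$. It follows that $D_\tau>a_\tau$ on the whole ring. The rest edges to $q_\tau$ have price $a_\tau$, so every ring state points to $q_\tau$ at time $\tau+1$. In particular, the policy has no cycle in the ring at that time.

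\noindent\textit{Step 5: the first two iterations of a slot.} Let $t$ be a slot. At times $t$, $t+1$ and $t+2$, the default edges have price $a_t+\Phi$. By Steps 2 and 3, an edge that leaves the ring and does not belong to this slot has price at least $a_t+L$ at these times. We may ignore such edges.

As $t-1$ is a rest time, $D_t=a_t+L$ on the ring. So at time $t+1$, each selected state $s$ points to its selector and has $D_{t+1}(s)=a_t+\varphi(s)$. Each unselected state uses its default edge and has $D_{t+1}=a_t+\Phi$. Note that all selectors of the slot now have cost $a_t$ to $C$, whether or not they fired.

By a \emph{successor} we mean one along a ring edge. Each selected state other than the sink has exactly one selected successor, at which $\varphi$ is smaller. It points to that successor at time $t+2$. A state with no selected successor points to its selector at time $t+2$, and so has $D_{t+2}=a_t+\varphi$.

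Call a state a \emph{side state} if it is an unselected successor of a selected state or, in a query slot, of $u_d$. A side state is $g$, the first junction of an unused lane, or the first interior state of an unused branch. It is not the sink and has no selected successor. Hence
\begin{equation}
\label{eqn:side}
D_{t+2}(s)>a_t\qquad\text{for every side state }s.
\end{equation}

\noindent\textit{Step 6: the third iteration of a slot.} Let $\lambda$ be the mean of $C$, so that the height is $w=\Lambda\lambda$.

\textit{Case 1: a query in direction $d$.} The sink has no selected successor. So at time $t+2$ it points to its selector, and all selected states have $D_{t+2}=a_t$. Every ring state has $D_{t+2}\ge a_t$, because the only edges in use that leave the ring are selector edges and default edges of this slot. At time $t+3$, the first junction of $Y_d$ switches to $q_{t+2}$. By \eqref{eqn:side}, all other selected states keep their edges.

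Exactly two edges at $u_d$ have the minimum price $a_t$ at time $t+2$. One starts $y$. The other starts $z$ in a comparison, and leads to $g$ in a height query. By \eqref{eqn:bias}, the second coordinates of their scores differ by
\[
R(y)-R(z)\qquad\text{or}\qquad R(y)+\kappa_d-\Lambda\lambda,
\]
respectively. So $u_d$ enters $Y_d$ at time $t+3$ exactly when the answer is yes. In that case $D_{t+3}(u_d)=a_{t+2}$, and otherwise $D_{t+3}(u_d)=a_t$. This gives (W3). At times $t+1$, $t+2$ and $t+3$, the state $u_{1-d}$ does not enter a lane, so the policy has no cycle in the ring.

\textit{Case 2: the final slot, $t=T-3$.} The root points to its selector at time $t+1$ and to $q_{t+1}$ at time $t+2$. So the policy has no cycle in the ring at these times, and $D_{t+2}=a_{t+1}$ on $C'$. By \eqref{eqn:side}, the states of $C'$ other than $r$ keep their edges at time $T$. Exactly two edges at $r$ have the minimum price $a_{t+1}$: its edge on $C'$ and its current edge. By \eqref{eqn:bias}, the second coordinates of their scores differ by $R(C')-2\Lambda\lambda=R(C')-R(C)>0$. Hence $\pi_T$ contains $C'$.

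\noindent\textit{Step 7: readiness.} We check (R1)--(R4) for $\pi_T$, with the roles of the halves exchanged. The words idle and working keep their old meaning here. Condition (R1) follows from Steps 1 and 6 and Lemma~\ref{lem:price}(1).

In a working branch that is not on $C'$, states $1,\dots,\ell-1$ have no selected successor, and so have $D_{T-1}\ge a_{T-3}$. At time $T-1$, a state numbered $p\le\ell-2=T+1$ thus sees price $a_{T-2}+\Phi+p<a_{T-3}$ on its parking edge, and at least $a_{T-3}$ on every other edge. This gives (R2).

At time $T-1$, a working output state sees price $a_{T-2}$ on its edge to the root. The edge to its gate has price $a_{T-1}+1<a_{T-2}$ if the gate fires, and price above $a_{T-1}+U>a_{T-2}$ otherwise. So the output state chooses the root exactly when its new bit is $1$. If the bit is $0$, its path under $\pi_T$ runs through the gate, the timer and the clock to $C$. This gives (R3).

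Finally, by \eqref{eqn:floor}, the working root has $D_\tau>2H$ for all $\tau<T$. An idle clock state has an edge of price $2H$ to the idle root, so it avoids the working root at times $1,\dots,T$. In particular, the first idle clock state has $D_{T-1}=2H$. An idle ring state thus has a rest edge of price $a_1+2H$ at time $T-1$, whereas its edge to the working root has price above $a_0+2H$. This gives (R4).
\end{proof}

\section{Lower bound for random rewards}
\label{sec:random}

We first treat Gaussian rewards whose means we may choose. We then remove the means by subdividing edges.

\subsection{Gaussian rewards.}

\begin{proposition}
\label{prop:gauss}
For every large integer $b$, there are a multigraph of size $\poly(b)$, numbers $\mu_e$ with $|\mu_e|\le\poly(b)$, and a policy $\pi_0$ with the following property. If the rewards are independent Gaussians with means $\mu_e$ and variance $1$, then with probability $1-O(1/b)$, mean-payoff Howard's PI started at $\pi_0$ takes at least $(3/2)^b/10$ iterations.
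\end{proposition}

We shall apply Theorem~\ref{thm:sim} to a program of size $\poly(b)$. Set
\[
\eta=b^{-2},\qquad J=b^7,\qquad\delta_j=b^4(2/3)^j,\qquad M_j=\lceil(3/2)^j\rceil\qquad(0\le j\le b).
\]
Each lane has $m=(b+1)^2$ fans, divided into \emph{groups} $0,\dots,b$ of $b+1$ fans each. Each fan has a branch labelled $*$ and branches labelled $-J,\dots,J$.

The rewards are $R(e)=-Kc(e)+\xi(e)$, where $K=16nb^5$ and the $\xi(e)$ are independent Gaussians of variance $1/(\ell+1)$. The mean of $\xi(e)$ is $i\eta$ if $e$ is the first edge of a branch labelled $i$, and is $0$ otherwise. Thus the total reward of a branch has variance $1$, and has mean $i\eta$ for label $i$ and mean $0$ for label $*$. With probability $1-O(1/b)$, all $|\xi(e)|$ are at most $2b^5$, and then Theorem~\ref{thm:sim} applies to $R/K$. Multiplying all rewards by a positive number affects neither the program nor Howard's PI. In particular, we may rescale to unit variances at the end. Almost surely no query compares equal numbers.

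Fix a ring and a direction $d$. Let $y^*$ be the route of $Y_d$ that takes $*$ in every fan. The \emph{position} of a route $y$ of $Y_d$ or $Z_d$ is $R(y)-R(y^*)$. The \emph{$j$-th list} of either lane consists of $(2J+1)M_j$ routes, indexed by pairs $(i,l)$ with $|i|\le J$ and $0\le l<M_j$. Route $(i,l)$ takes branch $i$ in the first fan of group $j$. In the other $b$ fans of that group, it takes $*$ or $0$ according to the binary digits of $l$. Elsewhere it takes $*$.

Divide $[-3\delta_j,3\delta_j]$ into $600$ \emph{cells} of length $\varepsilon_j=\delta_j/100$, and put
\[
\nu_j=M_j\varepsilon_j/\eta\in[b^6/100,\;b^6/50].
\]
The next lemma shows that short distances can be measured by counting routes.

\begin{lemma}
\label{lem:cells}
With probability $1-O(1/b)$, for each of the eight lanes and each $j$, every cell of $[-3\delta_j,3\delta_j]$ contains the positions of between $0.99\nu_j$ and $1.01\nu_j$ routes of the $j$-th list.
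\end{lemma}
\begin{proof}
There are $O(b)$ choices of lane, list and cell. Fix one, call the cell $I$, and drop the subscript $j$. The position of route $(i,l)$ is $i\eta+X_i+\zeta_l$, where $X_i$ is the centred reward of branch $i$ in the first fan of the group. The $X_i$ are independent standard Gaussians. They are independent of $\zeta=(\zeta_l)$, since $y^*$ uses only branches labelled $*$. Each $\zeta_l$ is a centred Gaussian of variance $O(b^2)$, so $\max_l|\zeta_l|\le b^4$ except with exponentially small probability. For $l\ne l'$, the Gaussian $\zeta_l-\zeta_{l'}$ has variance at least $2$. Hence the number $W$ of ordered pairs $(l,l')$ with $|\zeta_l-\zeta_{l'}|\le\varepsilon$ satisfies $\mathbb{E}W\le M+M^2\varepsilon$.

Let $\psi$ be the standard Gaussian density. Comparison with an integral shows that $\sum_{|i|\le J}\psi(x-i\eta)$ is at most $2/\eta$ for all $x$, and equals $(1+o(1))/\eta$ uniformly for $|x|\le4b^4$. Let $A_i$ be the number of $l$ for which route $(i,l)$ has its position in $I$, and let $A=\sum_iA_i$. If $\max_l|\zeta_l|\le b^4$, then $\mathbb{E}[A\mid\zeta]=(1+o(1))\nu$. Given $\zeta$, the $A_i$ are independent, so
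\[
\operatorname{Var}(A\mid\zeta)\le\sum_i\mathbb{E}[A_i^2\mid\zeta]
=\sum_{l,l'}\int_{(I-\zeta_l)\cap(I-\zeta_{l'})}\sum_i\psi(x-i\eta)\,dx\le\frac{2\varepsilon W}{\eta}.
\]
Apply Chebyshev's inequality given $\zeta$, and then average over $\zeta$. Apart from the exponentially small term, the probability that $|A-\nu|>0.01\nu$ is
\[
O\left(\frac{\varepsilon(M+M^2\varepsilon)}{\eta\nu^2}\right)=O\left(\frac1\nu+\eta\right)=O(b^{-2}).
\]
A union bound finishes the proof.
\end{proof}

A pair of \emph{markers at scale $j$} consists of routes $y_j^+$ and $y_j^-$ in the $j$-th list of $Y_d$, with positions in $[0.9\delta_j,1.1\delta_j]$ and $[-1.1\delta_j,-0.9\delta_j]$, respectively.

\begin{lemma}
\label{lem:calibrate}
There are a bound $P=\poly(b)$ and a deterministic \emph{calibration routine}, using $\poly(b)$ space and only comparisons between routes of $Y_d$ and $Z_d$, with the following property. On the event in Lemma~\ref{lem:cells}, for every $j\le b$, it finds markers at scales $0,\dots,j$ within $P(3/2)^j$ steps.
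\end{lemma}
\begin{proof}
We treat the scales in order, using the two $j$-th lists at scale $j$. To \emph{measure} a route $y$, scan the list of $Z_d$ and count the routes $z$ with $R(y^*)<R(z)<R(y)$. Accept $y$ as $y_j^+$ if the count lies in $[95\nu_j,105\nu_j]$. A position below $0.9\delta_j$ gives a count of at most $90.9\nu_j$, and a position above $1.1\delta_j$ gives at least $108.9\nu_j$. So an accepted route is a valid marker. A position in $[0.99\delta_j,\delta_j]$ gives a count in $[98\nu_j,101\nu_j]$, and the list of $Y_d$ contains such a route. The test for $y_j^-$ is symmetric.

For $j\le1$ we measure every route in the list of $Y_d$, which takes $\poly(b)$ steps. For larger $j$ this would be too slow, so we first filter the list. Scan the list of $Z_d$ for a route $z^+$ whose reward lies between those of $y_{j-1}^+$ and $y_{j-2}^+$. These markers have positions in $[1.35\delta_j,1.65\delta_j]$ and $[2.025\delta_j,2.475\delta_j]$. Hence $z^+$ exists, and its position lies in $[1.35\delta_j,2.475\delta_j]$. Find $z^-$ symmetrically. Now scan the list of $Y_d$, and measure only the routes with $R(z^-)<R(y)<R(z^+)$. There are at most $606\nu_j$ of these, and they include all valid markers. So scale $j$ takes $\poly(b)M_j$ steps, and summing over the scales gives the time bound. The routine stores only $O(b)$ routes and counters.
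\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
The memory holds the parity of the round and the configurations of four calibration routines, one for each ring and direction. In a round, the program does the following for each direction $d$ of the current ring.
\begin{enumerate}
\item Advance the calibration routine by $20bP$ steps, or until it ends. Let $j$ be the last completed scale.
\item Set $y=y^*$. For $i=0,\dots,j$, form $y'$ from $y$ by copying the choices of $y_i^-$ in group $i$. Ask whether $R(y')+\kappa_d>w$, and if so replace $y$ by $y'$.
\end{enumerate}
The two final routes form the output cycle. A round is a computation of length $\poly(b)$. We fix the kinds and directions of its queries by cycling through the four possibilities and inserting dummy queries. It is then a program of size $\poly(b)$.

Let $C_0$ take branch $-b^6$ in the first fan of each of its lanes, and $*$ elsewhere. Define $C_{-1}$ in the same way with branch $-2b^6$, and put $w_0=R(C_0)/2$. With probability $1-O(1/b)$, the event in Lemma~\ref{lem:cells} holds, Theorem~\ref{thm:sim} applies, and
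\[
R(C_{-1})<R(C_0),\qquad|w_0+\delta_0|\le0.1\delta_0,\qquad|R(y^*)+\kappa_d|\le0.1\delta_0
\]
for both rings and directions. Assume all of this.

Consider a round whose height $w$ lies in $[w_0,w_0+\delta_0/2]$. Call $R(y)+\kappa_d-w$ the \emph{excess}. At the start of step (2) it lies in $[0.3\delta_0,1.2\delta_0]$. Suppose it lies in $(0,1.65\delta_i]$ before index $i$ is processed. The groups are disjoint, so $R(y)-R(y')\in[0.9\delta_i,1.1\delta_i]$. If $y'$ is accepted, the new excess lies in $(0,0.75\delta_i]$. If not, the excess was already at most $1.1\delta_i$. Since $1.1\delta_i=1.65\delta_{i+1}$, induction shows that the final excess lies in $(0,1.1\delta_j]$. As $\kappa_0+\kappa_1=0$, the height rises by the average of the two final excesses. So the round succeeds.

In the $i$-th round on a given ring, each of its routines has been allowed $20bPi$ steps. By Lemma~\ref{lem:calibrate}, scale $0$ is complete, and either $j=b$ or $P(3/2)^{j+1}>20bPi$. Hence this round raises the height by at most
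\[
1.1\,\delta_0\left((2/3)^b+\frac{0.075}{bi}\right).
\]
Let $N=\lfloor(3/2)^b/10\rfloor$. Summed over $N$ rounds on each ring, these bounds total at most
\[
2.2\,\delta_0\left(0.1+\frac{0.075\,(1+\ln N)}{b}\right)<\frac{\delta_0}{2}.
\]
By induction, the height stays in $[w_0,w_0+\delta_0/2]$ and the first $2N$ rounds succeed. By Theorem~\ref{thm:sim}, the policies $\pi_0,\pi_T,\dots,\pi_{2NT}$ are distinct, so the run has at least $2N$ iterations.
\end{proof}

\subsection{Identically distributed rewards.}
The better of two parallel edges has a larger expected reward than a single edge. Long paths with a suitable mixture of single and double edges can therefore imitate the means $\mu_e$. We use the central limit theorem in total variation (Sirazhdinov and Mamatov~\cite{SM}). It states that if $X_1,X_2,\dots$ are independent and identically distributed, with a density and a finite third absolute moment, then $X_1+\dots+X_M$ is within total variation distance $O(M^{-1/2})$ of the Gaussian with the same mean and variance.

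\begin{theorem}
\label{thm:main}
There is a constant $\beta>0$ such that the following holds. Let $\mathcal{D}$ be a distribution on $\mathbb{R}$ with a bounded density and a finite third absolute moment. For every large $n$, there is a multigraph with at most $n$ edges such that, if the rewards are drawn independently from $\mathcal{D}$, then with probability $1-O(n^{-\beta})$, Howard's PI started at the myopic policy takes at least $2^{n^\beta}$ iterations. The bound holds simultaneously for the mean-payoff criterion and for every discount factor $\gamma\in[1-5^{-n},1)$.
\end{theorem}
\begin{proof}
Take the graph of Proposition~\ref{prop:gauss}. Let $E$ be its number of edges, and put
\[
B=bE,\qquad M=\Big\lceil bE\big(B+\max_e|\mu_e|\big)\Big\rceil^2.
\]
Let $m_1,v_1$ be the mean and variance of $\mathcal{D}$, and let $m_2,v_2$ be those of the maximum of two independent samples. Then $m_2>m_1$. Put $\sigma^2=M(v_1+v_2)$, and let $p_e$ be an integer nearest to $\mu_e\sigma/(m_2-m_1)$. For large $b$ we have $|p_e|\le M/2$.

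Replace each edge $e$ by a path of $2M+1$ steps through new states, where each step is a bundle of parallel edges. The first bundle has $B$ edges if $\pi_0$ uses $e$, and one edge otherwise. Of the remaining bundles, $M+p_e$ have two edges and $M-p_e$ have one. Draw all rewards from $\mathcal{D}$. Let $\widehat R(e)$ be the sum, over the bundles of $e$, of the largest reward in the bundle. These sums are independent.

Apply the central limit theorem separately to the single and the double bundles after the first. Their total is within distance $O(M^{-1/2})$ of a Gaussian with mean $M(m_1+m_2)+\mu_e\sigma+O(1)$ and variance $\sigma^2+p_e(v_2-v_1)$. The first bundle adds an independent variable of expected absolute value $O(B)$. Shifting a Gaussian by $x$ standard deviations, or multiplying its variance by $1+x$, moves it by $O(|x|)$ in total variation. Hence
\[
\big(\widehat R(e)-M(m_1+m_2)\big)/\sigma
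\]
is within distance $O((B+|\mu_e|)/\sqrt M)=O(1/(bE))$ of a Gaussian with mean $\mu_e$ and variance $1$. The joint distribution is thus within $O(1/b)$ of that in Proposition~\ref{prop:gauss}. Howard's PI is unchanged by applying a common increasing affine map to the rewards. So the conclusion of that proposition holds for the original graph with rewards $\widehat R$.

We now compare the mean-payoff runs on the two graphs. With probability at least $1-E/B=1-1/b$, the myopic policy enters the path of $\pi_0$'s edge at every original state. Both the myopic policy and Howard's rule use only the best edge of any bundle. So the new states never switch, and each policy in the run corresponds to a policy of the original graph. Under this correspondence, cycle means are divided by $2M+1$, and differences of bias between original states that reach the same cycle are unchanged. Almost surely distinct cycles have distinct means. Since all the paths have equal length, scores at original states are ordered in the same way in both graphs. Hence, with probability $1-O(1/b)$, the run from the myopic policy has at least $(3/2)^b/10$ iterations.

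For large $b$, the new graph has at most $b^C$ edges, where $C$ is an absolute constant. Take $b=\lfloor n^{1/C}\rfloor$ and $\beta=1/(2C)$. This proves the mean-payoff statement.

For the discounted statement, fix a policy and two distinct edges at one state. There are at most $n^22^n$ such choices. If the edges lead to different cycles, consider the difference of the two means. Otherwise consider the difference of the second coordinates of their scores. In both cases we get a linear form in the rewards with a coefficient of absolute value at least $1/n$. In the first case this holds because the cycles are disjoint. In the second it holds because one of the two edges is not in the policy. As the density is bounded, the form has absolute value below $4^{-n}$ with probability $O(n4^{-n})$. Also, all rewards lie in $[-n,n]$ with probability $1-O(n^{-2})$. So with probability $1-O(n^{-2})$ there are no ties, and Lemma~\ref{lem:discount} applies with $\Delta=4^{-n}$ and $\rho=n$. For large $n$ and $1-\gamma\le5^{-n}$, the discounted run then equals the mean-payoff run.
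\end{proof}

\begin{remark}
In smoothed analysis, an adversary chooses the rewards and independent noise is added. Choosing all rewards to be zero, Theorem~\ref{thm:main} gives a superpolynomial lower bound for Gaussian noise of every positive variance, on a graph that does not depend on the variance. If the initial policy must be fixed before the noise is drawn, Proposition~\ref{prop:gauss} gives such a bound with means in $[-1,1]$ and inverse-polynomial noise.
\end{remark}

\section{Bounds for arbitrary rewards}
\label{sec:arbitrary}

We now turn to the worst case. The first result is another application of Theorem~\ref{thm:sim}. The second is independent of it.

\subsection{Results.}

\begin{theorem}
\label{thm:pspace}
Given a DMDP with rational rewards, an initial policy and an edge $e$, it is PSPACE-complete to decide whether the policy returned by Howard's PI uses $e$. This holds under the mean-payoff criterion, and under the discounted criterion with $\gamma$ part of the input. Ties between improving edges may be broken by any fixed order.
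\end{theorem}

\begin{theorem}
\label{thm:upper}
On a discounted DMDP with $n$ states, Howard's PI takes fewer than $n2^n$ iterations. This holds for any number of actions, any discount factor, any initial policy, and any way of breaking ties between improving edges.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:pspace}.}
The run can be followed in polynomial space. For hardness, take a deterministic polynomial-space machine and an input. Choose $m$, polynomial in the input length, so that the machine halts within $N=2^m-3$ steps.

Use lanes with $m$ fans, each with two branches labelled $0$ and $1$, and put $\varepsilon=2^{-m}/(8n)$. In lane $Y_0$ of each ring, set $\xi=2^i\varepsilon$ on the first edge of branch $1$ of fan $i$, for $1\le i<m$. In ring $1$, also set $\xi=\varepsilon$ on the edge from the root into $Y_0$. Elsewhere set $\xi=0$. For every integer $0\le x<2^m$, the binary digits of $x$ then specify a $Y$-cycle of reward $x\varepsilon$ in ring $x\bmod2$. The choice in fan $m$ of $Y_0$ remains free.

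Let $C_{-1}$ and $C_0$ have rewards $\varepsilon$ and $2\varepsilon$. The program asks no queries. Its memory holds the round number and a configuration of the machine. In round $i\le N$, it advances the machine by one step unless it has halted, and outputs a cycle of reward $(i+2)\varepsilon$. This cycle takes branch $1$ in fan $m$ of $Y_0$ exactly when the machine has accepted. All $N$ rounds succeed.

In the discounted case, all scores are rationals of polynomial bit length. So Lemma~\ref{lem:discount} supplies a $\gamma$ of polynomial bit length for which the run is a greedy sequence. Under either criterion, Theorem~\ref{thm:sim} shows that $\pi_{NT}$ contains $C_N$, which lies in ring $1$ and has reward $(2^m-1)\varepsilon$.

We claim that $C_N$ is never broken. While it is present, it is the unique best cycle of the policy. By Lemma~\ref{lem:price}, its states can choose only edges of price $0$. As in Step 1 above, such an edge starts a path inside ring $1$ that rejoins $C_N$. All branches have equal length, and so do all routes. So this path rejoins $C_N$ after as many steps as the part of $C_N$ that it bypasses, and at each step it earns no more. The edge is therefore not an improvement under either criterion, and the current edge is retained.

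Let $e$ be the first edge of branch $1$ in fan $m$ of $Y_0$ in ring $1$. The returned policy uses $e$ if and only if the machine accepts. \qed

\subsection{Proof of Theorem~\ref{thm:upper}.}
Let $\pi_0,\dots,\pi_N$ be the run, and write $V_t=V^{\pi_t}$. Define the Bellman operator by $(\mathcal{B}V)(s)=\max_{e=(s,s')}(R(e)+\gamma V(s'))$. We use the standard facts that $\mathcal{B}$ is monotone, and that $V_t\le\mathcal{B}V_t\le V_{t+1}$ and $V_t\ne V_{t+1}$ for $t<N$ (Puterman~\cite[Section 6.4]{Puterman}). A cycle of $\pi_t$ is \emph{new} if $t\ge1$ and it is not a cycle of $\pi_{t-1}$.

Post and Ye~\cite{PostYe} bound the time between new cycles for the max-gain Simplex rule, and Goenka \emph{et al.}~\cite{Goenka} note that their argument extends to Howard's PI. We use the following explicit version.

\begin{lemma}
\label{lem:new}
If $t+n\le N$, then one of $\pi_{t+1},\dots,\pi_{t+n}$ has a new cycle.
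\end{lemma}
\begin{proof}
Otherwise every cycle of $\pi_{t+n}$ is a cycle of $\pi_t$, and $V_{t+n}=V_t$ on it. From any state, $\pi_{t+n}$ is on such a cycle after $n-1$ steps. Hence $V_{t+n}\le\mathcal{B}^{n-1}V_t\le V_{t+n-1}$, a contradiction.
\end{proof}

The improvement over~\cite{Goenka} comes from the next lemma, which lets us count sets of states in place of cycles.

\begin{lemma}
\label{lem:sets}
No two new cycles in a run have the same set of states.
\end{lemma}
\begin{proof}
Let $C$ be a cycle of $\pi_t$ and $C'$ a cycle of $\pi_{t'}$ on the same set $S$, where $1\le t<t'$. Under any policy, the discounted scores of the edges of $C$ sum to $R(C)+\gamma\sum_{s\in S}V(s)$, and likewise for $C'$. The edges of $C$ have maximum score under $\pi_{t-1}$, so $R(C)\ge R(C')$. The edges of $C'$ have maximum score under $\pi_{t'-1}$. It follows that the edges of $C$ do too.

Thus each edge $e=(s,s')$ of $C$ satisfies
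\[
V_{t'-1}(s)\le(\mathcal{B}V_{t'-1})(s)=R(e)+\gamma V_{t'-1}(s').
\]
Iterating around $C$ gives $V_{t'-1}\le V_t$ on $S$. Values never decrease, so $V_{t'-1}=V_t$ on $S$, and the displayed inequality is an equality. No state of $S$ therefore switches between $\pi_{t'-1}$ and $\pi_{t'}$, and $C'$ is not new.
\end{proof}

By Lemmas~\ref{lem:new} and~\ref{lem:sets}, $\lfloor N/n\rfloor\le2^n-1$. Hence $N<n2^n$. \qed

\section{Summary and outlook}

Randomness in the rewards does not by itself make Howard's PI efficient on DMDPs. On suitable graphs the algorithm takes $2^{n^{\Omega(1)}}$ iterations with independent, identically distributed rewards and the myopic initial policy. A polynomial average-case bound for continuous rewards must therefore restrict the graph or the discount factor. For arbitrary rewards, the output of the algorithm is PSPACE-complete to predict, and its worst-case number of iterations on discounted DMDPs is $2^{\Theta(n)}$ for every number of actions $k\ge2$.

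Several questions remain open.
\begin{itemize}
\item The exponent $\beta$ in Theorem~\ref{thm:main} is small, and we have not tried to optimise it. Can random rewards force $2^{\Omega(n)}$ iterations?
\item The graphs in Theorems~\ref{thm:main} and~\ref{thm:pspace} have states with polynomially many actions. Do the theorems hold with two actions per state?
\item Our graphs are highly structured. Which natural conditions on the graph make Howard's PI polynomial with random rewards?
\item What is the best base in Theorem~\ref{thm:upper}? For two actions it is at most the golden ratio~\cite{Goenka}. We do not know whether it approaches $2$ as the number of actions grows.
\end{itemize}

\end{document}
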